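\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\Prob}{{\bf P}}
\newcommand{\E}{{\bf E}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\U}{\mathbb{U}}
\newcommand{\eps}{\epsilon}
\newcommand{\p}{\partial}
\newcommand{\db}{\bar\partial}
\newcommand{\crad}{\mathfrak r}
\newcommand{\tO}{\widetilde O}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\one}{{\bf 1}}
\newcommand{\ball}{\mathcal B}
\renewcommand{\Re}{\mathop{\mathrm{Re}}}

\title{The optimal error exponent in the one-arm law\\ for critical 2D percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For critical site percolation on the triangular grid, the origin is shown to be connected to distance $R$ with probability $AR^{-5/48}(1+O(R^{-1+\eps}))$, for every $\eps>0$. The same holds in every smooth domain, with the conformal radius in place of $R$, and in this generality the exponent $-1$ is optimal.
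\end{abstract}

\section{Introduction}

Let each site of the triangular lattice of mesh $1$ be open or closed with probability $1/2$, independently of the others. For $X\subset\C$, write $0\leftrightarrow X$ if some open path starting at the origin meets $X$, and let $C_R=\{|z|=R\}$. Lawler, Schramm and Werner \cite{LSW} proved that $\Prob[0\leftrightarrow C_R]=R^{-5/48+o(1)}$. Here we show:

\begin{theorem}\label{t.disk}
There is a constant $A\in(0,\infty)$ such that for every $\eps>0$,
$$
\Prob[0\leftrightarrow C_R]=A\,R^{-5/48}\bigl(1+O(R^{-1+\eps})\bigr),\qquad R\to\infty .
$$
\end{theorem}

Schramm \cite[Problem 3.1]{S} asked for estimates of arm probabilities that go beyond the exponent. Power-law rates of convergence are known for Cardy's formula \cite{MNW,BCL} and for the exploration path \cite{BR}. From the latter, Du, Gao, Li and Zhuang \cite{DGLZ} obtained asymptotics with relative error $O(R^{-c})$, for an unspecified $c>0$, for half-plane arm events and for certain polychromatic events in the plane. The one-arm event is not covered there. In arguments of that kind, $c$ is inherited from the rate for the exploration path and from coupling constants. Our purpose is to find the true exponent of the error.

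Theorem~\ref{t.disk} is a special case of the next result. We write $\crad(U)$ for the conformal radius of $U$ about $0$.

\begin{theorem}\label{t.smooth}
Let $U\ni0$ be a bounded Jordan domain with $C^\infty$ boundary. With the same constant $A$, for every $\eps>0$,
$$
\Prob[0\leftrightarrow\p(RU)]=A\,\bigl(R\,\crad(U)\bigr)^{-5/48}\bigl(1+O(R^{-1+\eps})\bigr).
$$
\end{theorem}

\begin{theorem}\label{t.sharp}
There are smooth convex domains $U$ for which the relative error in Theorem~\ref{t.smooth} is not $o(1/R)$.
\end{theorem}

We expect the error to be $O(1/R)$, but have not been able to remove the $\eps$. We also do not claim the lower bound for the disk itself.

\medskip

The proof takes place on the lattice. Let $Z_n=\E[n^N]$, where $N$ is the number of interfaces surrounding the origin in a domain with open boundary. Then $Z_0$ is the one-arm probability. We show that adding one hexagon to the domain changes $\log Z_0$ and $\log Z_{\sqrt3}$ by $-\frac5{48}\lambda$ and $\frac1{16}\lambda$, up to $O(R^{-3+\eps})$, with the same local quantity $\lambda$. A second, independent relation says roughly that $Z_0/Z_{\sqrt3}$ is proportional to $\crad^{-1/6}$. Together these determine the sum of the $\lambda$'s, and hence $Z_0$. Both relations come from observables satisfying half of the discrete Cauchy--Riemann equations. Sections~\ref{s.wind}--\ref{s.bdry} supply the cancellations needed to treat such observables as holomorphic up to a relative error $R^{-1+\eps}$.

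Russo--Seymour--Welsh (RSW) theory and the usual arm estimates are taken for granted; the facts we use are stated in the appendix as (A1)--(A4). Smirnov's theorem \cite{Sm} and SLE enter only through the exponents quoted there.

\medskip\noindent{\bf Sources of the method.}
The loop representation with sources, and the three-term relation behind Lemma~\ref{l.tail}(i), are due to Khristoforov and Smirnov \cite{KS}. Tails passing over the configuration are a diagrammatic form of the nonlocal currents of \cite{BF,IWWZ,F}, resolved by the bracket of \cite{Ka}. Branching observables were used for the Ising model in \cite{CHI}. The response of a partition function to a local change of the domain is studied in \cite{Ken,CGS}. The differential equation \eqref{e.ode} is the eigenvalue equation for the operator of \cite{LSW}. Gaining a power by compactness at one scale and then iterating is the scheme of \cite{AL}.

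\section{Loops and tails}\label{s.loops}

We draw the sites as hexagons. A {\em lattice domain} is a Jordan domain whose closure is a finite union of hexagons. Its {\em spokes} are the half-edges pointing out of it. Its {\em mid-edges} are the midpoints of its edges and the tips of its spokes. Let $B_r$ be the lattice domain formed by the hexagons centered in $\{|z|\le r\}$.

Given an even set $S$ of mid-edges, called {\em sources}, a configuration is a set of half-edges with odd degree at the sources and even degree at all other vertices and mid-edges. It consists of disjoint loops and paths, and any piece of one of these is a {\em strand}. We use the uniform measure. The symmetric difference with a fixed path moves a source and preserves uniformity. Hence, in a simply connected region without sources, the strands are the interfaces of critical percolation. Given the configuration outside a lattice subdomain, the one inside is again uniform, with the occupied spokes as additional sources.

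When $S=\emptyset$, put $Z_n(D)=\E[n^N]$, where $N$ counts the loops around $0$ and $0^0=1$. Then $Z_0(D)$ is the probability that an open path joins $0$ to a hexagon of $D$ touching $\p D$. For $n=2\cos2\pi e$ with $0<e\le1/4$, set $x(n)=3e^2-1/12$, so that
$$
x(0)=5/48,\qquad x(\sqrt3)=-1/16 .
$$

The part of a configuration in $D\setminus B_r$ is a {\em diagram}: a family of disjoint arcs and loops in an annulus, with {\em inner ends} on $\p B_r$ and {\em outer ends} on $\p D$. A {\em weight of radius $r$} is a complex function of diagrams that is unchanged by erasing a contractible loop and by isotopies fixing $B_r$. The isotopy may move $\p D$ and the outer ends, so the same weight can be used in every $D$. We need two kinds.

\begin{itemize}
\item A {\em closed weight of fugacity $n$} is defined on diagrams without outer ends, and each noncontractible loop contributes a factor $n$. Its norm $\|w\|$ is the supremum of $|w|$ over diagrams without such loops.
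\item A {\em $(k,s)$-weight}, $k\ge1$, is defined on diagrams with $k$ outer ends, each given a lift to the universal cover of the annulus. It vanishes if two outer ends are joined, and it is multiplied by $e^{-2\pi is}$ when one lift is moved a full turn counterclockwise. Its norm is $\sup|w|$.
\end{itemize}

We write $\av w_{D,S}$, or $\av w_D$, for the expectation of $w$ when the outer ends are the spokes in $S$. If $|S|$ is odd, one more source is placed in $B_r$; its position does not matter. For $r'>r$, averaging over the configuration in $B_{r'}$ gives a weight $T_{r'}w$ of the same kind, of radius $r'$, with the same expectations.

The following exploration will be called {\em reduction to $k$ strands}. Fix the occupied spokes of $B_{r'}$, their number having the parity of $k$. For $\sigma=r'/2,r'/4,\dots$, follow every strand entering $B_{r'}$ until it leaves $B_{r'}$ or reaches $B_\sigma$. Stop at the first $\sigma$ for which at most $k$ strands reach $B_\sigma$. Delete the hexagons along the revealed strands, and let $D$ be the remaining component containing $B_\sigma$. This is a lattice domain whose occupied spokes are the tips of the strands that reached $B_\sigma$. Given everything outside $D$, the configuration in $D$ is uniform. If the exploration passes $\sigma$ without stopping, then at least $k+2$ strands cross $B_{r'}\setminus B_\sigma$.

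\medskip

Now let one source $z$ lie inside the annulus, and put $q=e^{i\pi/3}$, $\tau=q^2$. A {\em tail} is a simple curve in the annulus from a {\em base} on $\p D$ to $z$. The base counts as an outer end. Each crossing of the tail with a strand is replaced by a formal sum of two terms: the tail turns onto the strand, to the right with coefficient $q$ or to the left with coefficient $q^{-1}$, and the two remaining ends are joined. Weights are extended linearly to the resulting sums of diagrams.

This is the Kauffman bracket, with the tail lying above the plane. Since $-q^2-q^{-2}=1$ and $-q^3=1$, it is invariant under all three Reidemeister moves. So only the homotopy class of the tail matters, and $z$ may be retracted along its own strand. When $z$ moves, the tail is dragged along. A {\em conjugate tail} is resolved with $q$ and $q^{-1}$ exchanged, and satisfies the conjugates of the statements below.

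\begin{lemma}\label{l.tail}
Let $W(z)$ be the value of a weight on a configuration with a tail at $z$.
\begin{enumerate}
\item[(i)] If $z_1,z_2,z_3$ are the mid-edges around a vertex, in counterclockwise order, then $\sum_j\tau^j\,\E[W(z_j)]=0$.
\item[(ii)] Suppose that two configurations agree outside a disk containing no source other than the respective positions of $z$. If only one strand crosses a source-free collar around this disk, they give the same value of $W$.
\item[(iii)] Let $\mathcal D$ be the resolved diagram when the base is just counterclockwise of an outer end. Moving the base to the other side of that end gives $q^{-1}\mathcal D+q\,\mathcal D'$. Here $\mathcal D'$ is obtained by joining these two ends of $\mathcal D$ and adding a short arc between two new outer ends.
\end{enumerate}
In (ii), the disk may be adjacent to $\p D$; the collar is then a quadrilateral.
\end{lemma}

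\begin{proof}
For (i), take a configuration with odd degree at the vertex $v$ instead of at $z$, and let $\omega_j$ be its symmetric difference with the half-edge $vz_j$. If $v$ has degree one, the three diagrams are isotopic. If it has degree three, let the tail arrive between the first two strands. It reaches $z_1$ and $z_2$ freely, and crosses one strand to reach $z_3$. Thus $W(\omega_3)=q^{-1}W(\omega_1)+qW(\omega_2)$. In both cases $\sum\tau^jW(\omega_j)=0$.

For (ii), retract $z$ along the crossing strand and erase the contractible loops. Part (iii) is the resolution of a single crossing.
\end{proof}

\section{Cancellation due to winding}\label{s.wind}

\begin{proposition}\label{p.wind}
Let $k=1$ and $|s|\in\{\frac1{12},\frac14,\frac5{12}\}$, or let $k=3$ and $|s|=\frac13$. Put $\xi=(k^2-1)/12+3s^2$. Every $(k,s)$-weight of radius $r$ satisfies
$$
\|T_{r'}w\|\le C_\eps\,(r/r')^{\xi-\eps}\,\|w\|,\qquad r'>r\ge1 .
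$$
\end{proposition}

For $k\ge1$, let $\mu_{k,s}(K)$ be the upper limit as $r\to\infty$ of $\sup|\av w_{D,S}|$. The supremum is over $(k,s)$-weights of radius $r$ and norm at most $1$, lattice domains with $B_{Kr}\subset D$ and $B_{2Kr}\not\subset D$, and sets $S$ of $k$ spokes. Clearly $\mu_{k,s}\le1$. When $n=|2\cos2\pi s|\in\{0,\sqrt3\}$, put $\mu_{0,s}(K)=K^{-x(n)+\eps}$.

\begin{lemma}\label{l.rec}
Let $k\in\{2,3\}$ and $s\in[0,1]$, or $k=1$ and $s\in\{\frac1{12},\frac14,\frac5{12}\}$. For large $K$,
$$
\mu_{k,s}(K)\le C_\eps K^{-(k-1)/6}\Bigl(K^{-s}\mu_{k-1,s-1/6}(K/8)+K^{s-1}\mu_{k-1,s+1/6}(K/8)\Bigr).
$$
\end{lemma}

\begin{proof}
Take a sequence realizing the upper limit. Let $\phi$ map $D$ conformally onto the unit disk $\U$, with $\phi(0)=0$ and $\phi'(0)>0$. Let $\theta_1,\dots,\theta_k$ be the lifted angles of the images of the sources. Along a subsequence, $D/r$ converges in the Carath\'eodory sense and $e^{i\theta_j}\to\zeta_j$. If two of the $\zeta_j$ coincide, then by (A4) two sources are joined with probability tending to one, and there is nothing to prove.

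Replace the last source by a variable mid-edge $z\notin B_{2r}$, lifted to the cover. Attach a tail whose base has lifted angle $\vartheta$, and let $W^+(z)$ be the value of $w$ multiplied by
$$
q^{-\sum_{j<k}\lceil(\vartheta-\theta_j)/2\pi\rceil}.
$$
Define $W^-$ in the same way, with a conjugate tail and the conjugate factor. By Lemma~\ref{l.tail}(iii), $W^\pm$ does not depend on $\vartheta$. It vanishes if two sources outside $B_r$ are joined.

We may therefore choose a tail that crosses only the curves separating $z$ from $\p D$. These are $m$ arcs with two inner ends and, when $k=1$, the $N$ noncontractible loops. Resolving the outermost loop gives the factor
\begin{equation}\label{e.npm}
n_\pm=q^{\pm1}e^{-2\pi is}+q^{\mp1}e^{2\pi is}=2\cos2\pi(s\mp1/6).
\end{equation}
Hence
\begin{equation}\label{e.Wbd}
|W^\pm|\le 2^m|n_\pm|^N\,\|w\| .
\end{equation}
Each of the $m$ arcs crosses $B_{2r}\setminus B_r$, so $m$ is tame in the sense of (A2).

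Let $G^\pm=\E[W^\pm]$. If $k\ge2$ and $|z|\le4r$, the conditional expectation of $W^\pm$ given the outside of $B_{8r}$ is a $(k-1,s\mp1/6)$-weight of bounded norm. If $k=1$, we use \eqref{e.Wbd} and (A3) instead. In both cases
\begin{equation}\label{e.inner}
\limsup|G^\pm(z)|\le C_\eps\,\mu_{k-1,s\mp1/6}(K/8),\qquad 3r\le|z|\le4r .
\end{equation}

For fixed $K$, the variables $W^\pm$ are bounded in $L^2$. By Lemma~\ref{l.tail}(ii) and (A4), the $G^\pm$ are asymptotically equicontinuous in the variable $\zeta=\phi(z)$, up to the unit circle, away from $\zeta_1,\dots,\zeta_{k-1}$. Pass to limits. By Lemma~\ref{l.tail}(i) and Morera's theorem, $G^+$ is holomorphic and $G^-$ is antiholomorphic.

Put $\Pi(\zeta)=\prod_{j<k}(1-\zeta/\zeta_j)^{1/3}$ and
$$
h^+=\zeta^{\,s+(k-1)/6}\,G^+/\Pi,\qquad h^-=\bar\zeta^{\,-s+(k-1)/6}\,G^-/\overline\Pi .
$$
Both functions are single-valued. For real $\varphi$, the argument of $(1-e^{i\varphi})^{1/3}$ is $(\varphi+\pi)/6-\frac\pi3\lceil\varphi/2\pi\rceil$. So at $\zeta=e^{i\vartheta}$, up to constant unimodular factors, both $h^+$ and $h^-$ equal $e^{is\vartheta}\av w/|\Pi|$, where the last source is placed at $\zeta$.

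After adjusting these factors, $h^+(\zeta)$ and $h^-(1/\bar\zeta)$ glue to a holomorphic function $h$ on an annulus $\delta\le|\zeta|\le1/\delta$. The singularities at the $\zeta_j$ have order at most $1/3$ and are removable. By Koebe's theorem we may take $\delta\asymp1/K$, with \eqref{e.inner} valid on $|\zeta|=\delta$. Integrating $h(\zeta)\,d\zeta/(\zeta(\zeta-\zeta_k))$ over the boundary of the annulus gives
$$
|h(\zeta_k)|\le C\sup_{|\zeta|=\delta}|h^+|+C\delta\sup_{|\zeta|=\delta}|h^-| .
$$
Since $|\Pi|\le2$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.wind}]
By conjugation we may assume $s>0$. Lemma~\ref{l.rec} gives $\mu_{2,1/6}(K)\le CK^{-1/3}$, and then $\mu_{3,1/3}(K)\le CK^{-1}$. For $k=1$, the two terms of the lemma have the following decay exponents, up to $\eps$:
$$
s=\tfrac1{12}:\ \tfrac1{48},\ \tfrac{49}{48};\qquad
s=\tfrac14:\ \tfrac3{16},\ \tfrac{11}{16};\qquad
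s=\tfrac5{12}:\ \tfrac{25}{48},\ \tfrac{25}{48}.
$$
Thus $\mu_{k,s}(K)\le C_\eps K^{-\xi+\eps}$ in all cases.

Let $K$ be a power of $2$. Fix a diagram outside $B_{Kr}$ and reduce to $k$ strands, giving up at radius $r$. By (A1), the exploration ends at $\sigma=Lr$ with probability at most $C_\eps(L/K)^{\alpha-\eps}$, where $\alpha=((k+2)^2-1)/12>\xi$. Conditionally, the expectation of $w$ is either zero or an expectation of the kind appearing in $\mu_{k,s}(L)$. Summing over $L$ gives $\|T_{Kr}w\|\le C_\eps K^{-\xi+\eps}\|w\|$ for all $r\ge r(K)$. Now choose $K$ with $C_\eps\le K^\eps$ and iterate.
\end{proof}

\section{An approximate Cauchy theorem}\label{s.cauchy}

We first fix the geometry. Given $U$, choose a function $\Phi$ near $\overline U$ that equals $|z|$ near $0$, is smooth without critical points off $0$, and has $\p U$ as a level curve. Let $U_t=\{\Phi<t\}$, where $t$ ranges over a compact interval such that the family starts with a disk and goes slightly beyond $U$. Constants may depend on this family.

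For large $R$, list the hexagons in increasing order of $\Phi(\mathrm{center}/R)$. Let $\Lambda$ be an initial segment of the list, with last value $t$, and let $\Omega=RU_{t+C/R}$. Since $\Phi(\cdot/R)$ is nearly affine on the lattice scale, $\Lambda$ is a lattice domain. The lattice triangles centered at its vertices form a polygon $\Lambda^*\subset\Omega$, whose sides correspond to the spokes of $\Lambda$. The curves $\p\Lambda^*$ and $\p\Omega$ have parametrizations at bounded distance from each other, and we use these to identify spokes with points of $\p\Omega$.

Let $\phi:\Omega\to\U$ be conformal, with $\phi(0)=0$ and $\phi'(0)=1/\crad(\Omega)$. By the Kellogg--Warschawski theorem, $|\phi'|\asymp1/R$ and $|\phi^{(j)}|\le C_jR^{-j}$ on $\overline\Omega$. Let $R_1$ be a small constant multiple of $R$, so that $B_{100R_1}\subset\Lambda$ and $\p\Omega$ is nearly straight on scale $R_1$. Let $r_0$ be a large constant. For a spoke $a$ and $r_0\le r\le R_1$, let $H_r$ be the lattice domain cut off from $\Lambda$ by a crosscut following the circle of radius $r$ about $a$.

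From now on, $\tO(Y)$ denotes a quantity bounded by $C_\eps R^\eps Y$ for every $\eps>0$.

A function $G$ on mid-edges is extended to $\Omega$ by its value at a nearest mid-edge, and to $\p\Omega$ by its value at the corresponding spoke. Set
$$
\mathcal C(G,\psi)=2i\int_\Omega G\,\db\psi\,dA-\int_{\p\Omega}G\,\psi\,dz .
$$
This vanishes for holomorphic $G$. We say that $G$ has {\em size} $M$ on a ball $\ball$ of radius $r$ if $|G|\le M$ on $\ball$ and $|\mathcal C(G,\psi)|\le M$ for all $\psi$ supported in $\ball$ with $|\psi|\le1$ and $|\nabla\psi|\le1/r$. Sizes are subadditive. Multiplication by a holomorphic function $g$ multiplies the size by at most $C\sup(|g|+r|g'|)$.

\begin{lemma}\label{l.size}
Let $W(z)$ be as in Lemma~\ref{l.tail}, and let $\ball$ have radius $r\le R_1$. Suppose that $2\ball$ contains no source other than $z$ and avoids the hole of the annulus. Fix the configuration outside $2\ball$. If $|W|\le M$ for all configurations inside, then the conditional expectation $G(z)$ of $W(z)$ has size $\tO(M)$ on $\ball$.
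\end{lemma}

\begin{proof}
Let $v\in\ball$ be a vertex at distance at least $d$ from $\p\Lambda$, where $1\le d\le r/2$. We claim that the values of $G$ at the mid-edges $z_1,z_2,z_3$ around $v$ differ by $\tO(M/d)$.

Couple the three configurations as in Lemma~\ref{l.tail}(i). Reduce to three strands in the ball of radius $d$ about a hexagon at $v$, obtaining $D$ and $\sigma$. The three values of $W$ agree unless $v$ is joined to three distinct spokes of $D$. In that case $z_j$ is joined to spoke number $j+t$, for some $t\in\mathbb Z/3$. Retracting $z_j$ shows that $W(z_j)=W_{j+t}$, where $W_1,W_2,W_3$ are determined outside $D$ and satisfy $\sum\tau^jW_j=0$. Hence $W_j=\alpha+\beta\tau^j$ with $|\beta|\le M$.

Consider the variable equal to $\tau^t$ in this case and to $0$ otherwise. Averaged over a bounded neighborhood of $v$, it is a $(3,\pm1/3)$-weight, up to a unimodular constant. By Proposition~\ref{p.wind}, the conditional differences are $\tO(M/\sigma)$. By (A1), a given $\sigma$ has probability $\tO((\sigma/d)^2)$, and failure to stop has probability $\tO(d^{-2})$. Summing proves the claim.

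Similarly, the values of $G$ at consecutive spokes differ by $\tO(M/r)$. Indeed, by Lemma~\ref{l.tail}(ii) a difference requires three strands crossing a half-annulus from radius $r_0$ to radius $r/2$, and (A1) applies.

Now let $e_1,e_2,e_3$ be the oriented sides of the triangle centered at $v$. By Lemma~\ref{l.tail}(i), $\sum_jG(z_j)\int_{e_j}dz=0$. Therefore
$$
\sum_jG(z_j)\int_{e_j}\psi\,dz=2i\int_{\text{triangle}}G\,\db\psi\,dA+\tO\Bigl(\frac M{rd}\Bigr).
$$
Sum over $v$. The interior sides cancel, and the errors add up to $\tO(M)$.

It remains to replace $\Lambda^*$ by $\Omega$. The area integral changes by $O(M)$. For the boundary integral, join each corner of $\Lambda^*$ to the corresponding point of $\p\Omega$. This produces $O(r)$ relevant closed curves of bounded length, on each of which $\oint\psi\,dz=O(1/r)$. Each joining segment contributes $O(1)$ times the difference of $G$ at two consecutive spokes. The total is again $\tO(M)$.
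\end{proof}

\section{Four strands at the boundary}\label{s.bdry}

Fix a spoke $a$. For $H_r\subset D\subset\Lambda$, diagrams in $D\setminus H_r$ have their inner ends on the crosscut of $H_r$. A {\em $k$-leg weight of radius $r$} is a weight on such diagrams with $k$ outer ends that vanishes when two outer ends are joined. The notions of Section~\ref{s.loops} carry over, without lifts.

Let $\one$ be the four-leg weight of radius $r_0$ that equals $1$ whenever no two outer ends are joined. Write $\av\cdot_{r}$ for the expectation in $H_r$ with four equally spaced sources on its crosscut. The next result says that the effect of four distant strands is described by a single number, up to a relative error of first order.

\begin{proposition}\label{p.bdry}
Let $H_\sigma\subset D\subset H_{R_1}$, let $D$ have four sources on the crosscut of $H_\sigma$, and put $t_D=\av\one_D/\av\one_{R_1}$. Then $t_D=\tO((R/\sigma)^2)$, and every four-leg weight of radius $r\le\sigma$ satisfies
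$$
\av w_D=t_D\,\av w_{R_1}+\tO\bigl((r/\sigma)^3\,\|w\|\bigr).
$$
\end{proposition}

We begin with a statement about limits. Consider any sequence of data $(\Lambda,a,r,w)$ with $r\to\infty$ and $R/r\to\infty$, where $w$ is a $k$-leg weight of radius $r$ and norm at most $1$. All limits are taken along a fixed free ultrafilter, so they exist by compactness.

For fixed $L\le K$, consider also a sequence of domains $H_{Lr}\subset D\subset H_{Kr}$ with $k$ sources on the crosscut of $H_{Lr}$. After a translation, a rotation and scaling by $1/r$, these converge to a subdomain of the upper half-plane containing the half-disk of radius $L$. Let $g$ map the limit onto the upper half-plane, with $g(z)=-1/z+O(z)$ near $0$. By reflection and the area theorem, $g(z)=-1/z+O(1/L)$ for $|z|\le L/2$, and the images $y_1,\dots,y_k$ of the sources are $O(1/L)$. Put
$$
\Delta_k=\prod_{i<j\le k}|y_i-y_j|^{1/3},\qquad b_k=k(k-1)/6 ,
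$$
so that $\Delta_k=O(L^{-b_k})$.

\begin{lemma}\label{l.soft}
For $1\le k\le4$ there is a number $c$, which depends on the sequence $(\Lambda,a,r,w)$ but not on $K$, $L$, $D$ or the sources, such that
$$
|c|\le C,\qquad |\lim\av w_D-c\,\Delta_k|\le C_\eps L^{-b_k-1+\eps}.
$$
\end{lemma}

\begin{proof}
We may assume that $w$ is real and $L$ is large. Let $k=1$. The law of the configuration in $H_{Lr/2}$ does not depend on $D$, and this configuration determines $w$ unless three strands cross $H_{Lr/2}\setminus H_r$. By (A1), the limits $\lim\av w_D$ converge as $L\to\infty$ at the stated rate.

Let $k\ge2$. As in Lemma~\ref{l.rec}, we may assume that the $y_j$ are distinct, and we replace the last source by a variable point $z$. Put the base of its tail on $\p\Lambda$, between the radii $r$ and $2r$, on the side where $g>0$. The bound \eqref{e.Wbd} holds with $N=0$. As before, the expectations converge to a bounded holomorphic function $G$ of $y=g(z)$, continuous up to the real line away from $y_1,\dots,y_{k-1}$.

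If $y$ is real and lies to the left of $j$ of these points, Lemma~\ref{l.tail}(iii) shows that $G(y)$ is $q^j$ times the limit of $\av w_D$ with last source at $y$. Hence
$$
h(y)=G(y)\prod_{j<k}(y-y_j)^{-1/3}
$$
is real on the real line. It extends holomorphically by reflection, with removable singularities at the $y_j$.

For $|z|=3$, conditioning on the outside of $H_{4r}$ gives a $(k-1)$-leg weight of bounded norm that does not depend on $D$. By induction,
$$
G=c(z)\,\Delta_{k-1}+O(L^{-b_{k-1}-1+\eps})\qquad\hbox{on }|z|=3 .
$$
Here $c(z)$ is bounded. It is also continuous, being the uniform limit of $G/\Delta_{k-1}$ for well separated sources as $L\to\infty$.

Apply Cauchy's formula for $h(y_k)$ on the image of this half-circle together with its reflection. Up to $O(1/L)$, the curve, the kernel and the product defining $h$ do not depend on $D$. So $h(y_k)=c\,\Delta_{k-1}+O(L^{-b_{k-1}-1+\eps})$, where $c$ is a fixed integral of $c(z)$. Multiply by $\prod_{j<k}|y_k-y_j|^{1/3}$ and use $b_k=b_{k-1}+(k-1)/3$.
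\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.bdry}]
Let $K$ be a large power of $2$. We first show that, for a four-leg weight of radius $r$,
\begin{equation}\label{e.step}
\av w_{Kr}=0\quad\Longrightarrow\quad\|T_{Kr}w\|\le C_\eps K^{-3+\eps}\|w\|,
\end{equation}
provided that $r$ and $R/r$ are large enough, depending on $K$.

It suffices to argue along sequences as above. For equally spaced sources on $H_{Kr}$ we have $\Delta_4\asymp K^{-2}$, so the hypothesis gives $c=O(K^{-1+\eps})$. Lemma~\ref{l.soft} then gives $\lim\av w_D=O(L^{-3+\eps})$ for all $L\le K$. Fix a diagram outside $H_{Kr}$ and reduce to four strands. By (A1), the exploration ends at $Lr$ with probability $O((L/K)^{5-\eps})$. Summing over $L$ proves \eqref{e.step}.

The bound on $t_D$ follows from (A1). Let $\ell=\av\cdot_D-t_D\av\cdot_{R_1}$, and let $\|\ell\|_r$ be its norm on weights of radius $r$. Then $\ell(\one)=0$ and, by (A1), $\|\ell\|_\sigma=\tO(1)$. Given $w$ of radius $r\le\sigma/K$, put
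$$
w'=w-\frac{\av w_{Kr}}{\av\one_{Kr}}\,T_r\one .
$$
Then $\ell(w')=\ell(w)$ and $\av{w'}_{Kr}=0$. By \eqref{e.qm}, $\|w'\|\le C\|w\|$ with $C$ independent of $K$. So \eqref{e.step} gives $\|\ell\|_r\le C_\eps K^{-3+\eps}\|\ell\|_{Kr}$. Choose $K$ large and iterate. At the boundedly many scales where $r$ or $R/r$ is too small, use $\|\ell\|_r\le\|\ell\|_{Kr}$.
\end{proof}

\section{Adding one hexagon}\label{s.add}

\begin{proposition}\label{p.add}
Let $\Lambda'$ be obtained from $\Lambda$ by adding the next hexagon of the list. There is a real number $\lambda=\tO(R^{-2})$, depending only on $\Lambda$ and $\Lambda'$, with the following property. If $w$ is a closed weight of fugacity $n\in\{0,\sqrt3\}$ and radius $\rho\le R_1/200$, then
$$
\av w_{\Lambda'}=\bigl(1-x(n)\lambda\bigr)\av w_\Lambda+\tO\bigl((\rho/R)^{x(n)}\,\rho\,R^{-3}\,\|w\|\bigr).
$$
\end{proposition}

We may assume that $w$ is real and $\|w\|\le1$. Write
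$$
x=x(n),\qquad Z=\av w_\Lambda,\qquad M=(\rho/R)^x .
$$
By (A3), $Z=\tO(M)$.

Take as sources a spoke $a$ and a variable point $z$, and write $\zeta=\phi(z)/\phi(a)=e^{i\theta}$. For $0<\Re\theta<2\pi$, use the tail that is radial in $\zeta$. Join the two outer ends either by the boundary arc running counterclockwise from $a$ to the base, or by the complementary arc. Let $W_1$ and $W_2$ be the resulting values of $w$. Extend them to all $\theta$ by dragging the tail, and set
$$
V=(J_1,J_2)=(\E W_1,\E W_2).
$$
For $0<\Re\theta<2\pi$, $V$ is real at the spokes. Lemma~\ref{l.tail}(iii) and $q+q^{-1}=1$ give, configuration by configuration,
\begin{equation}\label{e.mono}
W_1(\theta+2\pi)=qn\,W_1(\theta)+q^{-1}W_2(\theta),\qquad W_2(\theta+2\pi)=W_1(\theta).
\end{equation}
The eigenvalues of this map are $e^{2\pi is}$, where $s$ runs over the two roots of $3s^2-s=x$. These roots are $-\frac1{12},\frac5{12}$ for $n=0$, and $\frac1{12},\frac14$ for $n=\sqrt3$. The corresponding components are
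$$
F_s=e^{2\pi is}J_1+q^{-1}J_2,\qquad F_s(\theta+2\pi)=e^{2\pi is}F_s(\theta).
$$

We now describe the continuous counterpart of $V$. Let $f$ be the solution of
\begin{equation}\label{e.ode}
3f''+\cot(\theta/2)\,f'+xf=0
\end{equation}
that is analytic at $0$ with $f(0)=1$, continued to the upper half-plane. It is real on $(-2\pi,2\pi)$, and $f=1-x\theta^2/10+O(\theta^4)$. Put $\mathbf f(\theta)=(f(\theta),f(\theta-2\pi))$.

In the variable $\zeta$, equation \eqref{e.ode} has a regular singular point at $0$, whose exponents are the same two roots $s$. So $f$ is a combination of two solutions $\zeta^sg_s(\zeta)$, with $g_s$ holomorphic in $\U$ and $g_s(0)=1$. It follows that $\mathbf f$ obeys \eqref{e.mono}. Both solutions occur in $f$, because $\mathbf f$ is real on $(0,2\pi)$ and $e^{2\pi is}$ is not real. Hence $\mathbf f$ and $\mathbf f'$ are linearly independent, and the $s$-component of $\mathbf f$ is $\nu_s\zeta^sg_s(\zeta)$ with $\nu_s\ne0$.

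Near $\theta=0$, the solution $Y=f(\theta-2\pi)-nf(\theta)$ is real for $\theta>0$. For $\theta<0$ it equals $q\,(f(\theta+2\pi)-nf(\theta))\in q\R$. Thus $Y(0)=0$. The exponents of \eqref{e.ode} at $\theta=0$ are $0$ and $1/3$, so $Y$ is a nonzero multiple of $\theta^{1/3}(1+O(\theta^2))$.

Near $a$ we use the branch $|\Re\theta|<\pi$. There $W_1$ is the value of $w$ when the tail starts from $a$ itself and stays near $a$. In particular, $J_1$ is real at the spokes on both sides of $a$. For dyadic $r\in[r_0,R_1/8]$, the phrase {\em at scale $r$} means on every ball of radius $r/100$ centered at a distance between $r/2$ and $r$ from $a$. For the smallest $r$, the arguments below also bound the absolute values throughout $H_r$.

\begin{lemma}\label{l.apriori}
\begin{enumerate}
\item[(a)] Let $\ball$ have radius $r/100$ and center at distance $r\in[100\rho,R_1]$ from $0$. Given any diagram outside $B_{4r}$, the conditional version of $F_s$ has size $\tO((\rho/r)^x)$ on $\ball$. Moreover, $F_s$ itself has size $\tO(M(r/R)^s)$ on $\ball$.
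\item[(b)] $V$ has size $\tO(M)$ on balls of radius $R_1/1600$ centered outside $B_{R_1}\cup H_{R_1/16}$.
\item[(c)] $J_2-nJ_1$ has size $\tO(M(r/R)^{1/3})$ at scale $r$.
\end{enumerate}
\end{lemma}

\begin{proof}
The powers of the map \eqref{e.mono} are bounded, so for upper bounds we may choose the tail freely. As in \eqref{e.Wbd}, this gives $|W_i|\le C2^mn^N$. Here $m$ counts the arcs with two inner ends that separate $z$ from $\p\Lambda$, and $N$ counts the noncontractible loops. None of these loops surrounds $z$.

Write $N(r,r')$ for the number of noncontractible loops in $B_{r'}\setminus B_r$. In (a), each of the $m$ arcs, and each noncontractible loop not contained in $B_{r/2}$, includes a strand of diameter at least $r/100$ in $B_{3r}\setminus2\ball$. Hence $|W_i|\le C^{m'}n^{N(\rho,r/2)}$, where $m'$ is tame and is determined by that region. Lemma~\ref{l.size} and (A3) give the first assertion.

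Fix a lift of $\ball$. Turning the lift of $a$ once counterclockwise decreases $\theta$ by $2\pi$. So, as functions of the diagram outside $B_{4r}$, the conditional versions of $F_s(z)$ and of $\mathcal C(F_s,\psi)$ are $(1,s)$-weights. Proposition~\ref{p.wind} now bounds the size of $F_s$ by $\tO((\rho/r)^x(r/R)^{3s^2})=\tO(M(r/R)^s)$.

Part (b) follows in the same way from $|W_i|\le C^{m'}n^{N(\rho,R_1/2)}$. For $z\in H_{R_1}$, such a bound holds with a majorant $\Xi$ that is determined outside $H_{R_1}$, and $\E\Xi=\tO(M)$.

For (c), observe that $W_2=nW_1$ unless two strands cross $H_{R_1}\setminus H_{2r}$. Given the outside of $H_{R_1}$, this has probability $\tO((r/R)^{1/3})$. Apply Lemma~\ref{l.size}.
\end{proof}

\begin{lemma}\label{l.exp}
On $H_{R_1/8}$ we have $J_1=Z+t\,\mathcal N+\mathcal E$, where $t=\tO(M)$ is a real constant and $\mathcal N$ does not depend on $w$ or $n$. The functions $\mathcal N$ and $\mathcal E$ are real at the spokes. At scale $r$ they have sizes $\tO((r/R)^2)$ and $\tO(M(r/R)^3)$, respectively.
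\end{lemma}

\begin{proof}
In the configuration without sources, reduce to four strands in $H_{R_1}$, obtaining $D$ and $\sigma$. Put $\sigma=0$ if the exploration has not stopped by radius $r_0$. For $z$ at scale $r$, couple this configuration with the one having sources $a,z$, so that they agree outside $H_{2r}$. On $\{\sigma\ge2r\}$ both give the same $D$.

The content of $D$, with the tail attached at $a$, resolves into a combination of pairings of the other occupied spokes of $D$. The coefficients sum to $1$, since $q+q^{-1}=1$. If there are at most two such spokes, there is only one pairing, and the two configurations give the same value of $w$. If there are four, the value is $\alpha+\beta\gamma$, where $\gamma$ is the coefficient of the pairing $(14)(23)$. The numbers $\alpha,\beta$ are real and determined outside $D$, and $|\beta|\le C\Xi$. Put $\beta=0$ in all other cases. By (A1), for each dyadic $\sigma_0$,
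$$
\E[|\beta|;\sigma=\sigma_0]=\tO(M(\sigma_0/R)^5).
$$

Given a diagram outside $H_{2r}$ with four outer ends, let $w_z$ be the conditional expectation of $\gamma$ with the sources $a,z$, minus that without them. It vanishes when two outer ends are joined, so it is a four-leg weight. Also $|\gamma|\le8$, because after erasing loops there are three arcs, and the tail need cross each at most once. By Lemma~\ref{l.size}, $z\mapsto w_z$ has size $\tO(1)$ at scale $r$, uniformly in the outer diagram.

Define $\mathcal N(z)=\av{w_z}_{R_1}$ and $t=\E[\beta\,t_D]$. Neither depends on $r$. The bounds on them follow from (A1) and Proposition~\ref{p.bdry}. The remainder is
$$
\mathcal E=\E\bigl[\beta\,(\av{w_z}_D-t_D\av{w_z}_{R_1});\,\sigma\ge2r\bigr]-\E[\beta\,t_D;\,\sigma<2r]\,\mathcal N+\E[W_1-w;\,\sigma<2r].
$$
Apply Proposition~\ref{p.bdry} to the weights $w_z$ and $\mathcal C(w_\cdot,\psi)$. It shows that the first term has size $\tO(\sum_\sigma M(\sigma/R)^5(r/\sigma)^3)=\tO(M(r/R)^3)$. The second term has size $\tO(M(r/R)^5)$. So does the third, by Lemma~\ref{l.size} and (A1).
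\end{proof}

Outside $B_{100\rho}\cup H_{r_0}$, define $P$ and $Q$ by
$$
V-Z\,\mathbf f=P\,\mathbf f+Q\,\mathbf f' ,
$$
and set $P=Q=0$ on $B_{100\rho}\cup H_{r_0}$. By \eqref{e.mono}, these functions are single-valued. They are real on $\p\Omega$.

\begin{lemma}\label{l.rh}
Let $G$ be $P$ or $Q$. Uniformly for $\chi$ in a bounded subset of $C^\infty(\overline\U)$,
$$
\int_\Omega G\,\chi(\zeta)\,|\zeta'|^2\,dA=\tO(M\rho/R).
$$
\end{lemma}

\begin{proof}
Near the origin, $P$ and $Q$ are combinations of the two functions $\zeta^{-s}F_s-Z\nu_sg_s$, with bounded holomorphic coefficients. So $G$ has size $\tO(M)$ on the balls of Lemma~\ref{l.apriori}(a), as it does on those of (b).

Near $a$, put $X_1=J_1-Zf$ and $X_2=J_2-nJ_1-ZY$. At scale $r$ we have $|\theta|\asymp r/R$. Lemmas~\ref{l.exp} and \ref{l.apriori}(c) show that $X_1$ and $X_2$ have sizes $\tO(M|\theta|^2)$ and $\tO(M|\theta|^{1/3})$. Since $fY'-f'Y\asymp\theta^{-2/3}$,
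$$
P=O(1)X_1+O(\theta^{5/3})X_2,\qquad Q=O(\theta)X_1+O(\theta^{2/3})X_2,
$$
again with holomorphic coefficients. Thus $G$ has size $\tO(Mr/R)$ at scale $r$.

Choose $\psi_0$ smooth on $\overline\U$ with $\db\psi_0=\chi$. Let $h$ be holomorphic in $\U$, with $h(0)$ real and $\Re h=-\Re(\zeta\psi_0)$ on the circle. Put
$$
\psi=\Bigl(\psi_0(\zeta)+\frac1\zeta\Bigl(h(\zeta)-h(0)\frac{1+\zeta}{1-\zeta}\Bigr)\Bigr)\zeta' .
$$
Then $\db\psi=\chi|\zeta'|^2$, and $\psi\,dz$ is real along $\p\Omega$. Moreover $\psi=O(1/r)$ and $\nabla\psi=O(1/r^2)$ at distance $r$ from $a$.

Multiply $\psi$ by a real cutoff vanishing near $B_{100\rho}$ and $H_{r_0}$, and call the product $\tilde\psi$. This changes $\int G\,\db\psi$ by $\tO(M\rho/R)$. Since the boundary term is real, $2\Re\int G\,\db\tilde\psi$ is the imaginary part of $\mathcal C(G,\tilde\psi)$. A partition of unity splits $\tilde\psi$ into $O(\log R)$ pieces supported in the balls above, and each piece contributes $\tO(M/R)$. This bounds the real part of the integral. Replacing $\chi$ by $i\chi$ bounds the imaginary part.
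\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.add}]
Let $a,b$ be the two spokes of $\Lambda$ that run along the new hexagon. According to the color of that hexagon, the configuration in $\Lambda$ has either no sources, or the sources $a,b$ joined by a short outside arc. Hence
\begin{equation}\label{e.half}
\av w_{\Lambda'}=\tfrac12\bigl(Z+J_1(b)\bigr).
\end{equation}

Fix a smooth function $\kappa$ of $|\theta|$ that equals $1$ near $\theta=0$ and is supported in $H_{R_1/8}$. Set
$$
\mathfrak m(G)=\Re\int_\Omega G\,\theta^{-3}\theta'\,\db\kappa\,dA .
$$
For a power series in $\theta$ with real coefficients, $\mathfrak m$ is $-\pi/2$ times the coefficient of $\theta^2$. So Lemma~\ref{l.rh} gives
$$
\mathfrak m(J_1-Z)=\frac{\pi x}{20}\,Z+\tO(M\rho/R).
$$

On the other hand, $\mathfrak m(\mathcal E)=\tO(M/R)$. To see this, let $\kappa_0$ be a cutoff like $\kappa$ on the scale $r_0$, and use $\psi=(\kappa-\kappa_0)\theta^{-3}\theta'$. The form $\psi\,dz$ is real along $\p\Omega$, as is $\mathcal E$. At scale $r$ we have $\psi=O(R^2/r^3)$, while $\mathcal E$ has size $\tO(M(r/R)^3)$. So each dyadic scale contributes $\tO(M/R)$ to $\mathcal C(\mathcal E,\psi)$, and the term containing $\db\kappa_0$ is of the same order. Therefore
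\begin{equation}\label{e.t}
t\,\mathfrak m(\mathcal N)=\frac{\pi x}{20}\,Z+\tO(M\rho/R).
\end{equation}

The quantity $Z_n(\Lambda)$ is the expectation of a closed weight of radius $1$ and bounded norm, and $Z_n(\Lambda)=R^{-x+o(1)}$ by (A3). Apply \eqref{e.t} to this weight, with $n=0$. As $t=\tO(M)$, we get $1/\mathfrak m(\mathcal N)=\tO(1)$.

Returning to a general $w$, Lemma~\ref{l.exp} gives $J_1(b)=Z+t\,\mathcal N(b)+\tO(MR^{-3})$ and $\mathcal N(b)=\tO(R^{-2})$. By \eqref{e.half} and \eqref{e.t}, the proposition holds with $\lambda=-\pi\mathcal N(b)/(40\,\mathfrak m(\mathcal N))$.
\end{proof}

\section{The discrete asymptotics}\label{s.final}

It remains to compute the sum of the numbers $\lambda$. We do so by converting fugacity $\sqrt3$ into fugacity $0$. Let $\nu=\nu_{1/12}\ne0$ be the constant of Section~\ref{s.add} for $n=\sqrt3$.

\begin{lemma}\label{l.convert}
For large dyadic $r$ there are closed weights $v_r$ of fugacity $0$ and radius $1000r$, which do not depend on $\Lambda$, such that for $1000r\le R_1/200$,
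$$
\|v_{2r}-T_{2000r}v_r\|=\tO(r^{-1-5/48}).
$$
If moreover $r\asymp R$, then
$$
\av{v_r}_\Lambda=\nu\,Z_{\sqrt3}(\Lambda)\,\crad(\Omega)^{-1/6}\bigl(1+\tO(1/R)\bigr).
$$
\end{lemma}

\begin{proof}
Let $s=1/12$, and let $F_s$ be the observable of Section~\ref{s.add} for the weight defining $Z_{\sqrt3}$. Let $\kappa_r(z)=r^{-2}\kappa_1(z/r)$ be a smooth radial probability density supported in $r\le|z|\le2r$. Put $k_r(z)=\pi^{-1}\int_{|y|\le|z|}\kappa_r\,dA$, so that $\db(k_r/z)=\kappa_r$.

A lift of $a$ determines a branch of $z^{-s}$ for which $F_s(z)z^{-s}$ is single-valued. Let $u_r$ be the conditional version of
$$
\int F_s(z)\,z^{-s}\,\kappa_r(z)\,dA
$$
given the diagram outside $B_{8r}$. It is a $(1,s)$-weight that does not depend on $\Lambda$. Use Lemma~\ref{l.apriori}(a), with the test function $z^{-s-1}(k_{2r}-k_r)$ for the second bound below. Since $\frac1{16}-\frac1{12}=-\frac1{48}$, we obtain
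\begin{equation}\label{e.u}
\|u_r\|=\tO(r^{-1/48}),\qquad\|u_{2r}-T_{16r}u_r\|=\tO(r^{-1-1/48}).
\end{equation}
For $r\asymp R$, Lemma~\ref{l.rh} allows us to replace $F_s$ by $Z_{\sqrt3}\,\nu\,\zeta^sg_s(\zeta)$. The mean value property then gives, uniformly in $a$,
\begin{equation}\label{e.ubd}
\av{u_r}_{\Lambda,\{a\}}=\nu\,Z_{\sqrt3}(\Lambda)\,\phi'(0)^s\,\overline{\phi(a)}^{\,s}\,\bigl(1+\tO(1/R)\bigr).
\end{equation}

Now move the source $a$ to an interior point $y$, with a conjugate tail. That is, form the function $G^-(y)$ of Lemma~\ref{l.rec} for the weight $u_r$. The product $G^-(y)\,\bar y^{-s}$ is single-valued. Let $v_r$ be the conditional version of
$$
\int G^-(y)\,\bar y^{-s}\,\kappa_{100r}(y)\,dA
$$
given the diagram outside $B_{1000r}$. By \eqref{e.npm}, a noncontractible loop contributes $2\cos2\pi(\frac1{12}+\frac16)=0$. So $v_r$ is a closed weight of fugacity $0$.

By \eqref{e.Wbd} and the conjugate of Lemma~\ref{l.size}, $G^-$ and its conditional versions have conjugate size $\tO(\|u_r\|)$ on balls of radius comparable to $r$ outside $B_{50r}$. To compare $v_{2r}$ with $v_r$, first replace $u_{2r}$ by $T_{16r}u_r$, using \eqref{e.u} and \eqref{e.Wbd}. Then replace $\kappa_{200r}$ by $\kappa_{100r}$, using the test function $\bar y^{-s-1}(k_{200r}-k_{100r})$. Each step costs $\tO(r^{-1-1/48-1/12})=\tO(r^{-1-5/48})$.

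Finally, let $r\asymp R$. The test function $\bar y^{-s-1}k_{100r}$ gives
$$
\av{v_r}_\Lambda=\frac i{2\pi}\int_{\p\Omega}G^-(y)\,\bar y^{-s-1}\,d\bar y+\tO(R^{-1-5/48}).
$$
The boundary values of $G^-$ are given by \eqref{e.ubd}. Since $\frac1{2\pi i}\int_{\p\Omega}(\phi(y)/y)^s\,dy/y=\phi'(0)^s$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{t.disk} and \ref{t.smooth}]
Let $\Lambda_0\subset\Lambda_1\subset\cdots$ be the $O(R^2)$ successive lattice domains of Section~\ref{s.cauchy}. Let $\crad_j$ be the conformal radii of the associated domains $\Omega$, and let $\lambda_j$ be given by Proposition~\ref{p.add}. For $n=0$ and $n=\sqrt3$,
\begin{equation}\label{e.incr}
\log\frac{Z_n(\Lambda_{j+1})}{Z_n(\Lambda_j)}=-x(n)\lambda_j+\tO(R^{-3}).
\end{equation}

Fix one $r\asymp R$ as in Lemma~\ref{l.convert}, and put $v=v_r$. By telescoping, $v$ has the same expectations as a sum of $O(\log R)$ closed weights of fugacity $0$, in which the term of radius $\rho$ has norm $\tO(\rho^{-1-5/48})$. For each term, the error in Proposition~\ref{p.add} is $\tO(R^{-3-5/48})$. Since $|\av v_{\Lambda_j}|=R^{-5/48+o(1)}$, relation \eqref{e.incr} with $n=0$ also holds for $|\av v|$ in place of $Z_0$.

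Thus the increments of $\log(|\av v|/Z_{\sqrt3})$ are $-(\frac5{48}+\frac1{16})\lambda_j+\tO(R^{-3})$. As $\frac5{48}+\frac1{16}=\frac16$, Lemma~\ref{l.convert} yields
$$
\sum_{i<j}\lambda_i=\log(\crad_j/\crad_0)+\tO(1/R).
$$
Summing \eqref{e.incr} now gives
\begin{equation}\label{e.main}
Z_0(\Lambda_j)\,\crad_j^{5/48}=Z_0(\Lambda_0)\,\crad_0^{5/48}\,\bigl(1+\tO(1/R)\bigr).
\end{equation}

The probability $\Prob[0\leftrightarrow\p(RU_t)]$ lies between $Z_0(\Lambda_i)$ and $Z_0(\Lambda_j)$, for two members of the sequence whose boundaries are within bounded distance of $\p(RU_t)$. Their conformal radii are $R\,\crad(U_t)+O(1)$. So \eqref{e.main} applies to these probabilities as well.

For a family of concentric disks, it says that $\log(R^{5/48}\Prob[0\leftrightarrow C_R])$ varies by $O(R^{-1+\eps})$ on $[R,2R]$. Summing over dyadic scales proves Theorem~\ref{t.disk}. For general $U$, \eqref{e.main} compares $RU$ with a disk of radius comparable to $R$, which proves Theorem~\ref{t.smooth}.
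\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.sharp}]
Let $U$ be smooth and convex, contain the square $(-1,1)^2$, and have the bottom side of this square in its boundary. We take the rows of the lattice to be horizontal. Put $p(R)=\Prob[0\leftrightarrow\p(RU)]$.

By RSW and the FKG inequality, with probability at least $c\,p(R)$ an open path inside $[-R/2,R/2]\times[-3R/2,R/2]$ joins $0$ to depth $R$. Independently, with probability at least $c$, a closed circuit surrounds this rectangle inside $(-R,R)\times(-2R,R)$. There are $O(R)$ possible lowest rows for the cluster of $0$. Hence there is $R_0\in[R,2R)$ such that, with probability at least $c'p(R)/R$, the cluster lies in $(-R,R)\times[-R_0,R)$ and reaches depth $R_0$.

Such a cluster meets $\p(R_0U)$, but lies inside $R'U$ for every $R'>R_0$. So $p$ has a jump of relative size at least $c'/R$ at $R_0$. Since $R$ was arbitrary, no continuous function approximates $p$ with relative error $o(1/R)$.
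\end{proof}

\appendix
\section{Appendix: a priori estimates}

\noindent{\bf (A1) Arms.}
Suppose that the number of sources in $B_r$ is odd and that there are none in $B_{r'}\setminus B_r$. For $j=3,5$, the probability that $j$ strands cross this annulus is at most $C_\eps(r/r')^{(j^2-1)/12-\eps}$.

This is the polychromatic exponent of Smirnov and Werner \cite{SW}. Because of the parity, colors are defined only after cutting the annulus, so we indicate the reduction. Reveal the hexagons along one crossing strand, and place the cut along it. The other strands enclose $j-2$ further disjoint arms in the unexplored region. The revealed strand and these arms have the same probabilities as in ordinary percolation, where they form a polychromatic $j$-arm event. The number of choices of the strand is controlled by (A2) and H\"older's inequality.

At the boundary, $j$ strands enclose $j-1$ alternating arms. For $2\le j\le6$, let $\pi_j(r,r')$ be the probability that $j$ strands cross $H_{r'}\setminus H_r$. Then
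$$
c_\eps(r/r')^{j(j-1)/6+\eps}\le\pi_j(r,r')\le C_\eps(r/r')^{j(j-1)/6-\eps}
$$
by the half-plane exponents of \cite{SW}. Arm separation and quasi-multiplicativity \cite{Kes,N} give
\begin{equation}\label{e.qm}
\av\one_{r'}\asymp\pi_4(r_0,r')\asymp\pi_4(r_0,r)\,\pi_4(r,r').
\end{equation}
The half-plane proofs apply to $\p\Lambda$: they use only RSW and convergence at a fixed ratio of radii, and $\p\Lambda$ is asymptotically straight on scales $1\ll r\ll R$.

\medskip\noindent{\bf (A2) Counting strands.}
For fixed $\delta>0$, the maximal number of disjoint strands of diameter at least $\delta r$ in a ball of radius $r$ has all exponential moments bounded, uniformly in $r$ and in the domain. We call a variable {\em tame} if it is bounded by a sum of boundedly many such counts.

Indeed, it suffices to bound the number of disjoint monochromatic crossings of a fixed annulus. Divide the annulus into $j$ thin annuli. By RSW and the BK inequality, each has $m$ disjoint crossings with probability at most $C_je^{-cm}$, where $c$ does not depend on $j$. Independence gives the bound $C_j'e^{-cjm}$, for every $j$.

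\medskip\noindent{\bf (A3) Nested loops.}
Let $N(r,r')$ count the noncontractible loops of ordinary percolation in $B_{r'}\setminus B_r$. For $n=0$ and for $1<n<2$,
$$
c_\eps(r/r')^{x(n)+\eps}\le\E\bigl[n^{N(r,r')}\bigr]\le C_\eps(r/r')^{x(n)-\eps}.
$$
By H\"older's inequality, the upper bound persists if a factor $C^m$ with $m$ tame is inserted. In particular, $Z_n(\Lambda)=R^{-x(n)+o(1)}$.

For $n=0$ this is the theorem of \cite{LSW}. For $n>1$, recall that the loops converge to $\mathrm{CLE}_6$ \cite{CN}. By \cite{SSW}, the decrements $X$ of the log conformal radii of the nested $\mathrm{CLE}_6$ loops are i.i.d., with
$$
\E[e^{uX}]=\frac1{2\cos\bigl(\pi\sqrt{1/9+4u/3}\,\bigr)},\qquad u<5/48 .
$$
This equals $1/n$ at $u=x(n)$. The renewal theorem, Koebe's theorem and (A2) give the estimate for a fixed ratio $K=r'/r$ as $r\to\infty$. In general, $N(r,r')$ is a sum of independent counts in annuli of ratio $K$, plus a nonnegative correction bounded by a sum of independent tame variables, one for each junction. Apply H\"older's inequality and take $K$ large.

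\medskip\noindent{\bf (A4) Rough boundaries.}
Consider an annulus in a lattice domain, or a quadrilateral with two opposite sides on its boundary, that is free of sources and is not at the lattice scale. The probability of a monochromatic crossing between the two boundary circles, or between the two other sides, tends to $0$ as their extremal distance tends to infinity. The convergence is uniform in the domain. This is the conformally invariant form of RSW; see \cite{KemS}. Two crossing strands force such a crossing.

\begin{thebibliography}{IWWZ}\small
\bibitem[AL]{AL} M. Avellaneda and F.-H. Lin, Compactness methods in the theory of homogenization, Comm. Pure Appl. Math. 40 (1987).
\bibitem[BF]{BF} D. Bernard and G. Felder, Quantum group symmetries in two-dimensional lattice quantum field theory, Nuclear Phys. B 365 (1991).
\bibitem[BCL]{BCL} I. Binder, L. Chayes and H. K. Lei, On the rate of convergence for critical crossing probabilities, arXiv:1210.1917.
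\bibitem[BR]{BR} I. Binder and L. Richards, Power rate of convergence of discrete curves: framework and applications, arXiv:2407.10243.
\bibitem[CN]{CN} F. Camia and C. M. Newman, Two-dimensional critical percolation: the full scaling limit, Comm. Math. Phys. 268 (2006).
\bibitem[CGS]{CGS} D. Chelkak, A. Glazman and S. Smirnov, Discrete stress-energy tensor in the loop $O(n)$ model, arXiv:1604.06339.
\bibitem[CHI]{CHI} D. Chelkak, C. Hongler and K. Izyurov, Conformal invariance of spin correlations in the planar Ising model, Ann. of Math. 181 (2015).
\bibitem[DGLZ]{DGLZ} H. Du, Y. Gao, X. Li and Z. Zhuang, Sharp asymptotics for arm probabilities in critical planar percolation, Comm. Math. Phys. 405 (2024), arXiv:2205.15901.
\bibitem[F]{F} P. Fendley, Integrability and braided tensor categories, arXiv:2008.02292.
\bibitem[IWWZ]{IWWZ} Y. Ikhlef, R. Weston, M. Wheeler and P. Zinn-Justin, Discrete holomorphicity and quantized affine algebras, arXiv:1302.4649.
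\bibitem[Ka]{Ka} L. H. Kauffman, State models and the Jones polynomial, Topology 26 (1987).
\bibitem[KeS]{KemS} A. Kemppainen and S. Smirnov, Random curves, scaling limits and Loewner evolutions, Ann. Probab. 45 (2017).
\bibitem[Ken]{Ken} R. Kenyon, The asymptotic determinant of the discrete Laplacian, Acta Math. 185 (2000).
\bibitem[Kes]{Kes} H. Kesten, Scaling relations for 2D-percolation, Comm. Math. Phys. 109 (1987).
\bibitem[KS]{KS} M. Khristoforov and S. Smirnov, Percolation and $O(1)$ loop model, arXiv:2111.15612.
\bibitem[LSW]{LSW} G. F. Lawler, O. Schramm and W. Werner, One-arm exponent for critical 2D percolation, Electron. J. Probab. 7 (2002), no.~2.
\bibitem[MNW]{MNW} D. Mendelson, A. Nachmias and S. S. Watson, Rate of convergence for Cardy's formula, arXiv:1210.4201.
\bibitem[N]{N} P. Nolin, Near-critical percolation in two dimensions, Electron. J. Probab. 13 (2008), 1562--1623.
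\bibitem[S]{S} O. Schramm, Conformally invariant scaling limits: an overview and a collection of problems, Proc. ICM 2006, Vol.~I.
\bibitem[SSW]{SSW} O. Schramm, S. Sheffield and D. B. Wilson, Conformal radii for conformal loop ensembles, Comm. Math. Phys. 288 (2009).
\bibitem[Sm]{Sm} S. Smirnov, Critical percolation in the plane: conformal invariance, Cardy's formula, scaling limits, C. R. Acad. Sci. Paris S\'er. I 333 (2001).
\bibitem[SW]{SW} S. Smirnov and W. Werner, Critical exponents for two-dimensional percolation, Math. Res. Lett. 8 (2001).
\end{thebibliography}

\end{document}
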